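# Swinging By Overfitting: Optimal Reusable Holdouts and Leaderboards

Claude

*Autonomous unpublished manuscript*

**Abstract.** A reusable holdout checks $k$ adaptively chosen claims about a population and corrects at most $m$ of them. The standard sample bound for accuracy $\alpha$ is $\tilde O(\sqrt m\,\log k/\alpha^2)$. We show that $\tilde O\big((\sqrt m/\alpha+1/\alpha^2)\log k\big)$ samples suffice, which is optimal up to logarithmic factors. The mechanism is efficient, differentially private and variance-sensitive.

This settles the leaderboard problem of Blum and Hardt up to polylogarithmic factors in $n$: the optimal error is $\sqrt{\log k/n}$, whereas the best previous rate was $n^{-2/5}$. It also answers a question of Lyu and Talwar and improves the population rate for private nonconvex optimization. The method's treatment of overfitting resembles that of saddle points in Allen-Zhu's Natasha2.

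## 1. Problem and results

Let $P$ be an unknown distribution on a set $X$. For a function $q$ on $X$, write $Pq$ for its population mean and $S[q]$ for its mean on a sample $S$.

A mechanism holds $n$ i.i.d. samples from $P$. In each round an analyst submits a query $q:X\to[-1,1]$ and a closed interval $I$, which is a claim that $Pq\in I$. The analyst is adaptive and may know $P$, but does not see the sample. The mechanism either *accepts* or returns a *correction* $a\in\mathbb R$. The game ends after $k$ rounds or $m$ corrections. A reply is **$\alpha$-valid** if

- it is an acceptance and $\operatorname{dist}(Pq,I)\le\alpha$, or
- it is a correction, $\operatorname{dist}(Pq,I)\ge\alpha/2$, and $|a-Pq|\le\alpha/4$.

This is the reusable holdout of Dwork et al. [7]. With $m=k$ and $I=\{0\}$, a valid mechanism answers $k$ arbitrary adaptive queries to accuracy $\alpha$, reading an acceptance as the answer $0$. We call this the *dense case*.

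A mechanism is $(\varepsilon,\delta)$-differentially private if, for every analyst, the transcript laws $\mu,\mu'$ on samples differing in one point satisfy $\mu(A)\le e^\varepsilon\mu'(A)+\delta$ for all events $A$.

**Theorem 1.** Let $1\le m\le k$, $0<\alpha\le v\le1$ and $\varepsilon,\delta,\beta\in(0,\tfrac12]$. There is an $(\varepsilon,\delta)$-differentially private mechanism using
$$n=\tilde O\left(\Big(\frac{\sqrt m}{\varepsilon\alpha}+\frac{v}{\alpha^2}\Big)\log(2k)\right)$$
samples with the following guarantee. For every $P$ and every analyst whose queries always satisfy $Pq^2\le v$, all replies are $\alpha$-valid with probability at least $1-\beta$.

The hidden factor is polylogarithmic in $m,1/\alpha,1/\beta,1/\delta$ and does not involve $k$. The mechanism uses $O(n(k+m\log(1/\beta)))$ query evaluations and arithmetic operations.

Taking $v=1$ imposes no restriction on the analyst. Answering $m$ adaptive queries over a large universe requires $\Omega(\sqrt m/\alpha+1/\alpha^2)$ samples, even without privacy [21; see also 3]. So for $v=1$ and $\varepsilon=\frac12$, Theorem 1 is optimal up to logarithmic factors.

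### Comparison with previous results

The table suppresses secondary logarithmic factors.

| Problem | Previous bound | This paper |
|---|---|---|
| Reusable holdout, samples | $\sqrt m\log k/\alpha^2$ [7, 3] | $(\sqrt m/\alpha+1/\alpha^2)\log k$ |
| Leaderboard, error | $n^{-1/3}$ [5], then $n^{-2/5}$ [12] | $\sqrt{\log k/n}$ |
| Universe of size $N$, samples | $\sqrt{\log N}\log k/\alpha^3$ [3] | $\sqrt{\log N}\log k/\alpha^2$ |
| $k$ queries, error on $q$ | $k^{1/4}\sqrt{\operatorname{Var}(q)/n}+\sqrt k/n$ [10; see also 4] | $\sqrt{\operatorname{Var}(q)/n}+\sqrt k/n$ |
| Private nonconvex optimization, population gradient norm | $n^{-1/3}+(\sqrt d/\varepsilon n)^{1/2}$ [2] | $n^{-1/2}+(\sqrt d/\varepsilon n)^{2/3}$ |

The leaderboard bound matches the $\Omega(\sqrt{\log k/n})$ lower bound of Blum and Hardt [5], closing the gap left open in [5, 12].

For a universe of size $N$, Lyu and Talwar [17] prove the lower bound $\Omega\big(\sqrt{\log N}\log k/(\alpha^2\log(1/\alpha))\big)$. We match it, up to polylogarithmic factors in $\log N$ and $1/\alpha$, in the parameter range where it applies. They also prove an $\alpha^{-3}$ lower bound for mechanisms that must be accurate on the sample as well, and ask whether that assumption can be removed. Our result shows that it cannot. Our replies need not be close to the empirical means, so neither that bound nor the related one in [19] applies to them.

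The recent preprint [22] takes up the question of whether $\tilde O(\min\{\sqrt k,\sqrt{\log N}\}/\alpha+1/\alpha^2)$ samples suffice for $k$ adaptive queries. I had access to its statement of this question but not to its theorems. I therefore claim no priority for the non-private dense bound $\tilde O(\sqrt k/\alpha+1/\alpha^2)$, and I cannot rule out further overlap. Theorem 1 strengthens that bound in three ways: it pays polynomially only for corrections, it scales with $v$, and it is private. Each of the four applications in Section 5 uses one of these strengthenings.

## 2. The idea

Before Natasha2 [1], online methods avoided saddle points by adding blind random noise. Natasha2 runs a cheap online test instead. If the test finds a bad direction, the algorithm steps along it and charges the step to a bounded potential. If it finds none, the algorithm is in a safe zone, where a faster method stabilized by a retraction term is valid.

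Standard holdouts also rely on blind noise. They add enough to obtain privacy parameter $\varepsilon\approx\alpha$, so that the analyst can never find a query on which the sample is biased. We add only enough for constant $\varepsilon$, and let the analyst find such queries.

We give sample point $z$ the weight $\psi'(h(z))$, where
$$\psi(x)=x+H(x),\qquad H(x)=\max_{|s|\le1}\big(sx-s^2/2\big).$$
Here $H$ is the Huber function, so $\psi'$ is 1-Lipschitz, takes values in $[0,2]$, and has $\psi'(0)=1$. Consider the potential
$$\Phi(h)=S[\psi(h)]-Ph=(S[h]-Ph)+S[H(h)].$$
Its derivative in direction $q$ is the bias of the weighted sample on $q$. Thus a query that overfits gives a descent direction for $\Phi$. The term $H$ resembles the retraction. We show that it keeps $\mathbb E\Phi(h)$ from being very negative when $h$ is computed privately, so few descent steps are possible.

A second sample detects the bias of the first, a third detects the bias of the second, and so on. The number of repairs decreases geometrically along this chain.

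This design resembles that of [1]; none of that paper's lemmas is used. Several ideas should be credited:

- The tests are a form of the sparse vector technique, analyzed in the spirit of target charging [6].
- The reweighting is related to the dense model theorem [20].
- The use of average KL stability follows [10].
- The telescoping of squared errors resembles the $H^\infty$ analysis of the LMS algorithm [14].
- Using one estimator to flag the errors of another also appears in robust streaming [11].

## 3. The mechanism

Let $c\le\frac14$ be a small absolute constant, fixed in Section 4.4. The letter $C$ denotes absolute constants that do not depend on $c$. Set
$$L=\lceil\log_2 2m\rceil,\quad M=2^L,\quad R=\lceil\log_2(2/\beta)\rceil,\quad \lambda=\ln\frac{16kLR}{\beta},$$
$$\tau=\frac{\alpha}{16L},\quad \gamma=\frac{c\tau}{L},\quad \sigma=\frac\gamma\lambda,\quad \eta=\frac1{4v},\quad \delta_0=\min\Big\{\delta,\Big(\frac{\gamma^2v}{M}\Big)^2\Big\},\quad \Lambda=\ln\frac1{\delta_0}.$$

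The mechanism has $R$ independent *copies*, used one after another. Each copy has its own disjoint sample blocks $S_1,\dots,S_{L+1}$, of sizes
$$n_j=\left\lceil\frac{80\Lambda\sqrt{U_j}}{\sigma\varepsilon}+\frac{v}{\sigma\gamma}\right\rceil,\qquad U_j=6\cdot2^{L-j}.$$
The total sample size is therefore
$$O\left(R\lambda\Big(\frac{L^2\Lambda\sqrt m}{\varepsilon\alpha}+\frac{L^5v}{\alpha^2}\Big)\right),\qquad \Lambda=O\Big(\log\frac{m}{\alpha\delta}\Big),\tag{1}$$
as claimed in Theorem 1.

A copy maintains a counter $W$ and functions $h_1,\dots,h_{L+1}:X\to\mathbb R$, all initially zero. The function $h_{L+1}$ never changes. Block $j$ estimates $Pq$ by
$$\hat P_jq=S_j[\psi'(h_j)\,q].$$

The data affect the transcript only through the following operation.

> $\mathrm{Probe}(u,A)$: draw $y=u+\xi$, where $\xi$ is fresh Laplace noise of scale $\sigma$. Return $\bot$ if $y\in A$, and return $y$ otherwise.

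On receiving $(q,I)$, the active copy proceeds as follows.

1. **Scan.** For $\ell=1,\dots,L$, run $\mathrm{Probe}(\hat P_\ell q-\hat P_{\ell+1}q,\,[-\tau,\tau])$. If all return $\bot$, go to step 3. At the first that does not, called an *alarm at $\ell$*, go to step 2.
2. **Repair.** Draw $J\in\{\ell,\dots,L\}$ with $\Pr[J\ge j]=2^{\ell-j}$. For $j=\ell,\dots,J$, in increasing order, *update level $j$*:
$$d\leftarrow\mathrm{Probe}(\hat P_jq-\hat P_{j+1}q,\,\emptyset),\qquad h_j\leftarrow h_j-\eta\,d\,q,\qquad W\leftarrow W+2^j.$$
After these updates, *abort* if $W\ge M$. Otherwise return to step 1.
3. **Reply** with $\mathrm{Probe}\big(\hat P_1q,\ \{y:\operatorname{dist}(y,I)\le3\alpha/4\}\big)$, where $\bot$ means accept.

When a copy aborts, the current query passes to the next copy. If all copies abort, the mechanism halts and fails.

Each repair adds at least 2 to $W$, so a copy makes at most $M/2$ repairs. Since $M<4k$, it makes at most $6kL$ probes. Only the values of $h_j$ on $S_j$ need to be stored, and each scan or repair takes $O(n)$ operations. This gives the stated running time.

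## 4. Proof of Theorem 1

Until Section 4.5 we study one copy, facing an arbitrary analyst who makes at most $k$ queries and receives at most $m$ corrections.

The *transcript* consists of the analyst's coins and queries, all probe outputs, and all values of $J$. It determines every $h_j$. A probe comparing blocks $j$ and $j+1$ is said to be on *link $j$*. The probe in step 3 is on link 0.

### 4.1 Privacy

**Lemma 2.** Let $\mu,\mu'$ be the transcript laws of two sequential experiments of bounded length. Suppose that, given the past, each step is of one of two kinds:

- it has the same law in both experiments; or
- it is $\mathrm{Probe}(u_t,A_t)$ in one and $\mathrm{Probe}(u'_t,A_t)$ in the other.

Suppose at most $U\ge1$ steps of the second kind return a value other than $\bot$, and that
$$\Delta_t:=\frac{|u_t-u'_t|}{\sigma}\le\varepsilon_0:=\frac{\varepsilon}{20\Lambda\sqrt U}.$$
Then:

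(a) $\mu(d\mu/d\mu'>e^\varepsilon)\le\delta_0$, and likewise with $\mu$ and $\mu'$ exchanged.

(b) $\mathrm{KL}(\mu'\|\mu)\le3\,\mathbb E_{\mu'}\sum_t\Delta_t^2\,\mathbf 1[\text{output}_t\ne\bot]$, where the sum is over steps of the second kind.

*Proof.* Consider one step of the second kind, with conditional laws $\nu,\nu'$. Put $r=d\nu/d\nu'\in[e^{-\Delta_t},e^{\Delta_t}]$, $p=\nu'(\text{output}\ne\bot)$ and $\kappa=e^{\Delta_t}-1$.

Outputs other than $\bot$ contribute at most $p\kappa$ to $\mathbb E_{\nu'}|r-1|$. The output $\bot$ contributes $|\nu(\bot)-\nu'(\bot)|$, which is also at most $p\kappa$ by taking complements. Since $\Delta_t\le1/40$,
$$\mathbb E_{\nu'}(r-1)^2\le2p\kappa^2\le3p\Delta_t^2.\tag{2}$$
For $r\ge\frac12$ we have $r-1-\ln r\le(r-1)^2$. Hence $\mathrm{KL}(\nu'\|\nu)\le3p\Delta_t^2$, and the chain rule gives (b).

For (a), let $s=4\Lambda/\varepsilon\ge2$ and $\theta=5s^2\varepsilon_0^2=1/(5U)$. Note that $s\varepsilon_0\le\frac15$. Taylor's theorem gives
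$$r^s\le1+s(r-1)+\tfrac23s^2(r-1)^2,$$
so (2) yields $\mathbb E_{\nu'}r^s\le1+2ps^2\varepsilon_0^2$. Also $r^s\ge0.8$ and $1-e^{-\theta}\ge\theta/2$. Therefore
$$\mathbb E_{\nu'}\big[r^se^{-\theta\mathbf 1[\text{output}\ne\bot]}\big]\le1+2ps^2\varepsilon_0^2-0.4\,p\theta=1.$$
The running product of these factors is a supermartingale under $\mu'$. It follows that $\mathbb E_{\mu'}(d\mu/d\mu')^s\le e^{\theta U}=e^{1/5}$, and so
$$\mu(d\mu/d\mu'>e^\varepsilon)\le e^{1/5-(s-1)\varepsilon}\le e^{1/5-2\Lambda}\le\delta_0.$$
The hypotheses are symmetric in $\mu$ and $\mu'$. ∎

We check that Lemma 2 applies to the mechanism. Before the last repair we have $W<M$, so level $j$ is updated at most $2^{L-j}$ times. Every alarm at $j$ is followed by an update of level $j$. Thus link $j\ge1$ has at most $2\cdot2^{L-j}$ outputs other than $\bot$, and link 0 has at most $m\le2^L$. Block $S_j$ is used only on links $j-1$ and $j$, which together have at most $U_j$ such outputs.

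Fix the past transcript and replace one point $z\in S_j$ by $z'$. A probe using $S_j$ on query $q$ then has
$$\Delta_t\le\frac{2(|q(z)|+|q(z')|)}{n_j\sigma}\le\frac{4}{n_j\sigma}\le\frac{\varepsilon}{20\Lambda\sqrt{U_j}}.\tag{3}$$
All other steps have unchanged conditional laws. So Lemma 2 applies with $U=U_j$, and part (a) shows that the transcript is $(\varepsilon,\delta_0)$-differentially private. This argument does not use the promise $Pq^2\le v$.

### 4.2 Replies are valid

Draw the $6kL$ noise variables in advance. Let $Y$ be the maximum of their absolute values and of $|\hat P_{L+1}q-Pq|$ over all queries $q$ received by the copy.

**Lemma 3.** For all $t\ge0$,
$$\Pr[Y>4\gamma(1+t)]\le\frac{\beta}{2R}e^{-t}.$$
In particular, $\mathbb EY^2\le C\gamma^2$ and $\mathbb E(4+Y)^4\le C$. If $Y\le4\gamma$, every reply of the copy is $\alpha$-valid.

*Proof.* Each noise variable exceeds $\gamma(1+t)$ in absolute value with probability $e^{-\lambda(1+t)}$.

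Consider a shadow run with the same coins and the same blocks $S_1,\dots,S_L$. In it, every scan probe on link $L$ returns $\bot$, and the run stops as soon as $J=L$ is drawn. Its queries, at most $k$ of them, are independent of $S_{L+1}$.

The real run agrees with the shadow run until the first alarm at $L$ or the first draw $J=L$. Either event leads to adding $2^L=M$ to $W$, so the copy aborts before receiving another query. Hence every real query is a shadow query.

For a fixed query with $Pq^2\le v$, Bernstein's inequality gives
$$|S_{L+1}[q]-Pq|\le\sqrt{2vx/n_{L+1}}+2x/n_{L+1}$$
with probability at least $1-2e^{-x}$. Take $x=\lambda(1+t)$. Since $n_{L+1}\ge v\lambda/\gamma^2\ge\lambda/\gamma$, the right side is at most $4\gamma(1+t)$. A union bound gives total failure probability at most $8kLe^{-\lambda(1+t)}\le\frac\beta{2R}e^{-t}$.

Now suppose $Y\le4\gamma$, so that $Y\le\tau$. A reply is given only after a scan with no alarm. At that time $|\hat P_jq-\hat P_{j+1}q|\le2\tau$ for every $j$. The noisy value $y$ in step 3 therefore satisfies
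$$|y-Pq|\le2L\tau+2\tau\le\alpha/4.$$
An acceptance then implies $\operatorname{dist}(Pq,I)\le\alpha$. A correction equals $y$ and implies $\operatorname{dist}(Pq,I)\ge\alpha/2$. ∎

It remains to show that the copy is unlikely to abort.

### 4.3 The potential cannot fall far

Let $\Phi_j=S_j[\psi(h_j)]-Ph_j$, evaluated when the copy stops.

**Lemma 4.** Let $1\le j\le L$.

(a) For any function $g:X\to[0,\infty)$ determined by the transcript,
$$\mathbb E\,S_j[g]\le2\,\mathbb E\,Pg+\sqrt{\delta_0\,\mathbb E\|g\|_\infty^2}.$$

(b) $\mathbb E\,\Phi_j\ge-C\eta\gamma^2\,2^{L-j}$.

*Proof.* Let $z$ be the first point of $S_j$, and let $z'\sim P$ be independent. Let $\mu$ be the joint law of the samples, $z'$ and the transcript. Let $\mu'$ be the corresponding law when the copy is run with $z'$ in place of $z$.

The transcript has the same marginal law under both. Under $\mu'$ it is independent of $z$. The mechanism is symmetric in the points of $S_j$, so any integrable $g$ determined by the transcript satisfies
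$$\mathbb E_\mu g(z)=\mathbb E_{\mu'}g(z')=\mathbb E\,S_j[g],\qquad \mathbb E_{\mu'}g(z)=\mathbb E\,Pg.\tag{4}$$
Lemma 2 applies conditionally on the samples and $z'$, and $e^\varepsilon\le2$.

(a) Split $\mathbb E_\mu g(z)$ according to whether $d\mu/d\mu'\le2$. The first part is at most $2\,\mathbb E_{\mu'}g(z)$. The second part is over an event of probability at most $\delta_0$, and Cauchy–Schwarz bounds it.

(b) Let $\rho=d\mu'/d\mu$. By (4),
$$\mathbb E\,\Phi_j=\mathbb E_\mu\big[H(h_j(z))-(\rho-1)h_j(z)\big].$$
When $\rho\le2$, the definition of $H$ with $s=\rho-1$ shows that the integrand is at least $-(\rho-1)^2/2$. In that range we also have $(\rho-1)^2/4\le\rho\ln\rho-\rho+1$. When $\rho>2$, the integrand is at least $-\rho\|h_j\|_\infty$, and $\mu'(\rho>2)\le\delta_0$. Hence
$$\mathbb E\,\Phi_j\ge-2\,\mathrm{KL}(\mu'\|\mu)-\sqrt{\delta_0\,\mathbb E\|h_j\|_\infty^2}.\tag{5}$$

Let $G$ be the sum of $q^2$ over the probes that use $S_j$ and do not return $\bot$. Then $PG\le U_jv$ and $\|G\|_\infty\le U_j$. Since $\sqrt{\delta_0}\le v$, part (a) gives $\mathbb E\,S_j[G]\le3U_jv$. Combining Lemma 2(b), (3), (4) and $n_j\sigma\ge v/\gamma$,
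$$\mathrm{KL}(\mu'\|\mu)\le\frac{24\,\mathbb E_{\mu'}[G(z)+G(z')]}{(n_j\sigma)^2}\le\frac{96\,U_jv}{(n_j\sigma)^2}\le\frac{96\,U_j\gamma^2}{v}\le C\eta\gamma^22^{L-j}.$$

Every update has $|d|\le4+Y$, so $\|h_j\|_\infty\le\eta M(4+Y)$. By Lemma 3, the square root in (5) is at most $C\eta M\sqrt{\delta_0}\le C\eta\gamma^2$. ∎

### 4.4 Repairs lower the potential

An alarm at $\ell$ does not reveal which of the two blocks is wrong. Updating level $\ell$ alone could therefore raise its potential. The random depth $J$ makes these possible increases cancel along the chain.

**Lemma 5.** If $c$ is small enough, the copy aborts with probability at most $\frac12$.

*Proof.* For the current query write $e_j=\hat P_jq-Pq$. Since $\psi'$ is 1-Lipschitz, an update of level $j$ changes its potential by at most
$$-\eta\,d\,e_j+\tfrac12\eta^2d^2S_j[q^2].$$

Let $g_j=\sum d^2q^2$, summed over the updates of level $j$. This function is determined by the transcript. It satisfies $Pg_j\le v\sum d^2$ and $\|g_j\|_\infty\le M(4+Y)^2$. Lemma 4(a) gives
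$$\mathbb E\,S_j[g_j]\le2v\,\mathbb E\sum d^2+C\gamma^2v.$$
Each potential starts at zero, and $\eta v=\frac14$. Summing over levels with weights $2^j$, we obtain
$$\sum_{j=1}^L2^j\,\mathbb E\,\Phi_j\le\eta\,\mathbb E\sum_{\text{repairs}}Q+C\eta M\gamma^2,\qquad Q=\sum_{j=\ell}^J2^j\Big(-d_je_j+\frac{d_j^2}4\Big).\tag{6}$$
Here $d_j$ is the value used at level $j$ in the repair concerned.

Condition on all samples and on everything up to and including an alarm at $\ell$. The updates are made in increasing order, so $h_j$ and $h_{j+1}$ are still unchanged when $d_j$ is drawn. Thus $d_j=D_j+\xi_j$, where $D_j=e_j-e_{j+1}$ is fixed by the conditioning. The noise $\xi_j$ is independent of $J$, with mean 0 and variance $2\sigma^2$. Averaging over it,
$$\mathbb E_{\xi_j}\Big[-d_je_j+\frac{d_j^2}{4}\Big]=-D_je_j+\frac{D_j^2}4+\frac{\sigma^2}2=\frac{e_{j+1}^2-e_j^2}{2}-\frac{D_j^2}{4}+\frac{\sigma^2}{2}.$$
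The coefficient $2^j\Pr[J\ge j]$ equals $2^\ell$ for every $j\in\{\ell,\dots,L\}$, so the squared errors telescope:
$$\mathbb E[Q\mid\text{past}]\le2^\ell\Big(\frac{e_{L+1}^2}{2}-\frac{D_\ell^2}{4}+\frac{L\sigma^2}{2}\Big).$$
We have $|e_{L+1}|\le Y$. The alarm implies $|D_\ell|+Y\ge\tau$, and hence $D_\ell^2\ge\tau^2/2-Y^2$. So, pathwise,
$$\mathbb E[Q\mid\text{past}]\le2^\ell\big(-\tau^2/8+Y^2+L\sigma^2\big).\tag{7}$$

Let $V=\sum_{\text{repairs}}2^\ell$. Before the last repair this sum is at most $W<M$, so $V\le2M$ always. The number of repairs is bounded, so we may sum (7) over repairs and take expectations. Using (6), Lemma 3 and $\sigma\le\gamma$,
$$\sum_{j=1}^L2^j\,\mathbb E\,\Phi_j\le-\frac{\eta\tau^2}{8}\,\mathbb EV+C\eta LM\gamma^2.$$
By Lemma 4(b), the left side is at least $-C\eta LM\gamma^2$. Therefore
$$\mathbb EV\le CLM\gamma^2/\tau^2=Cc^2M/L.$$

A repair starting at $\ell$ increases $W$ by $(L-\ell+1)2^\ell\le L2^\ell$ in conditional expectation. So the final counter satisfies $\mathbb EW\le L\,\mathbb EV\le Cc^2M$. Fix $c$ so that $Cc^2\le\frac12$. Markov's inequality gives $\Pr[W\ge M]\le\frac12$. ∎

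### 4.5 Combining the copies

When a copy starts, its samples are independent of the past. Lemmas 3 and 5 therefore apply to it conditionally on that past. All $R$ copies abort with probability at most $2^{-R}\le\beta/2$. Some copy gives an invalid reply with probability at most $R\cdot\beta/(2R)=\beta/2$.

Each data point belongs to one copy. With the other points fixed, the interaction before that copy does not depend on the point, and the interaction after it is post-processing. Privacy follows from Section 4.1. This proves Theorem 1. ∎

## 5. Consequences

In Sections 5.1 and 5.2 we bound the number of corrections, assuming valid replies. We then choose $m$ just above that bound, or $m=k$ if this is smaller. With valid replies, the game does not end early.

### 5.1 Leaderboards

An analyst adaptively submits $k$ models, with loss functions $q_t:X\to[0,1]$. After each submission the leaderboard publishes a score $b_t$. Following [5], its error is
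$$\max_{t\le k}\Big|b_t-\min_{i\le t}Pq_i\Big|.$$

**Corollary 6.** For any fixed $\beta$, there is a leaderboard whose error is $O\big(\log^3n\cdot\sqrt{\log(2k)/n}\big)$ with probability at least $1-\beta$.

*Proof.* Use Theorem 1 with $v=1$ and $\varepsilon=\delta=\frac12$. Start with $b_0=1$, and in round $t$ submit $(q_t,[b_{t-1},\infty))$. On acceptance set $b_t=b_{t-1}$. On a correction $a$ set $b_t=a$.

Assume the replies are valid. A correction has $Pq_t\le b_{t-1}-\alpha/2$, so it lowers the score by at least $\alpha/4$. The score never falls below $-\alpha/4$. Hence there are at most $4/\alpha+1$ corrections.

For $i\le t$ we have $b_t\le b_i\le Pq_i+\alpha$. Also, $b_t$ is either 1 or within $\alpha/4$ of some $Pq_i$ with $i\le t$. So the error is at most $\alpha$.

With $m=O(1/\alpha)$, bound (1) is $O\big(\log(2k)\log^6(2/\alpha)/\alpha^2\big)$. Solving for $\alpha$ gives the claim. ∎

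### 5.2 Finite universes

**Corollary 7.** If $|X|=N\ge2$, then $k$ adaptive queries can be answered to accuracy $\alpha$, with probability at least $1-\beta$ and with $(\varepsilon,\delta)$-differential privacy, using
$$\tilde O\Big(\frac{\sqrt{\log N}\,\log(2k)}{\varepsilon\alpha^2}\Big)$$
samples. The hidden factor is polylogarithmic in $\log N,1/\alpha,1/\beta,1/\delta$.

*Proof.* We use multiplicative weights, as in [13]. Keep a distribution $\pi$ on $X$, initially uniform. On query $q$, submit $(q,\{\pi q\})$. On acceptance, answer $\pi q$. On a correction $a$, answer $a$ and update
$$\pi(x)\propto\pi(x)\,e^{s\alpha q(x)/2},\qquad s=\operatorname{sign}(a-\pi q).$$
Validity gives $s(Pq-\pi q)\ge\alpha/2$. By Hoeffding's lemma, the update changes $\mathrm{KL}(P\|\pi)$ by at most $-\alpha^2/4+\alpha^2/8=-\alpha^2/8$. This divergence is nonnegative and is initially at most $\ln N$. So there are at most $8\ln N/\alpha^2$ corrections. Apply Theorem 1 with $v=1$. ∎

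In the last two applications, $\tilde O$ hides logarithms of all parameters.

### 5.3 A Bernstein bound for adaptive queries

**Corollary 8.** There is an $(\varepsilon,\delta)$-differentially private mechanism that answers $k$ adaptive queries $q_t:X\to[0,1]$ so that, with probability at least $1-\beta$, for all $t$,
$$|a_t-Pq_t|\le\tilde O\Big(\sqrt{\frac{\operatorname{Var}_P(q_t)}{n}}+\frac{\sqrt k}{\varepsilon n}\Big).$$
The variances need not be known.

*Proof.* Use the dense case of Theorem 1 with $O(k\log(2/\alpha))$ queries and $v=\min\{1,8\alpha\sqrt k/\varepsilon\}$. Since $v/\alpha^2\le8\sqrt k/(\varepsilon\alpha)$, the $n$ samples support $\alpha=\tilde O(\sqrt k/(\varepsilon n))$.

If $\alpha>\frac18$ the claim is trivial. If $v=1$, answer each query directly. Otherwise $8\alpha\le v<1$, and $\zeta:=\alpha/\sqrt v=\tilde O(n^{-1/2})$.

Suppose $|f|\le1$ and $Pf^2\le u$, where $v\le u\le1$. Asking $\sqrt{v/u}\,f$ and rescaling gives an estimate $\mathrm{Est}(f,u)$ of $Pf$ with error at most $\zeta\sqrt u\le u/8$. To answer $q$:

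1. Let $b$ be $\mathrm{Est}(q,1)$ clipped to $[0,1]$. Put $f=q-b$ and $u=1$.
2. While $u\ge2v$ and $\mathrm{Est}(f^2,u)\le u/4$, halve $u$.
3. Output $b+\mathrm{Est}(f,u)$.

With valid replies, step 1 gives $Pf^2\le\operatorname{Var}(q)+\zeta^2$, and step 2 preserves $Pf^4\le Pf^2\le u$. When the loop ends, either $u<2v$ or $Pf^2\ge u/8$. The final error is thus at most
$$\zeta\sqrt u\le2\alpha+3\zeta\sqrt{\operatorname{Var}(q)}.$$

Formally, Theorem 1 is applied to the analyst who knows $P$ and replaces any query violating the promise by zero. While the replies are valid, no replacement occurs. ∎

### 5.4 Private nonconvex optimization

Suppose that for every $z$, the function $f(\cdot;z):\mathbb R^d\to\mathbb R$ is 1-Lipschitz and has a 1-Lipschitz gradient. Let $F(x)=\mathbb E_{z\sim P}f(x;z)$, and suppose $F(x_0)-\inf F\le1$.

Arora et al. [2] obtain gradient norm $\tilde O((\sqrt d/\varepsilon n)^{2/3})$ for the empirical loss, but only $\tilde O(n^{-1/3}+(\sqrt d/\varepsilon n)^{1/2})$ for $F$. These rates are still quoted as the best known in [23]. Better empirical rates are known in low dimension using exponential time [16]. We obtain the empirical rate of [2] for the population, plus the ordinary sampling error.

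**Corollary 9.** There is an $(\varepsilon,\delta)$-differentially private algorithm that, with probability at least $1-\beta$, outputs $x$ with
$$\|\nabla F(x)\|\le\tilde O\Big(\frac1{\sqrt n}+\Big(\frac{\sqrt d}{\varepsilon n}\Big)^{2/3}\Big).$$

*Proof.* **Vector queries.** We use Kashin's representation [15, 18], as in [9]. There is an absolute constant $K\ge1$ and, for each $d$, a matrix $A\in\mathbb R^{d\times2d}$ of operator norm at most 1 with the following property. Every $u$ in the unit ball equals $Aw$ for some $w$ with $\|w\|_\infty\le K/\sqrt d$. Choose the shortest such $w$.

The mean of a function with values in the unit ball can therefore be estimated to Euclidean error $\sqrt2K\alpha'$. It suffices to ask the $2d$ scalar queries $\sqrt d\,w_i/K$ at accuracy $\alpha'$.

**Descent.** Fix a target $\alpha\le1$ and put $r=\alpha/4$. Suppose we have estimates with $\|g_t-\nabla F(x_t)\|\le r$. If $\|g_t\|\le3r$, output $x_t$, whose gradient norm is at most $\alpha$. Otherwise set $x_{t+1}=x_t-rg_t/\|g_t\|$. By smoothness,
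$$F(x_{t+1})\le F(x_t)-r(\|g_t\|-r)+r^2/2\le F(x_t)-3\alpha^2/32.$$
So the method stops at some $t<T:=\lceil11/\alpha^2\rceil$. We halt it after $T$ steps in any case.

**Gradient estimates.** We use dyadic gradient differences, as in [8, 2]. Let $p=\lceil\log_2(1/r)\rceil$. At time $t$, let $j$ be the largest integer at most $p$ such that $2^j$ divides $t$.

- If $j=p$, estimate $\nabla F(x_t)$ directly.
- Otherwise, estimate the mean of $\nabla f(x_t;z)-\nabla f(x_{t-2^j};z)$ and add it to $g_{t-2^j}$.

Each $g_t$ is a sum of at most $p+1$ estimates, so error $r/(p+1)$ in each is enough. There are $O(T/2^j)$ vector queries at scale $j$, and their values have norm at most $2^jr$. After normalization they need accuracy $2^{-j}/(p+1)$.

Serve each scale with its own dense instance of Theorem 1, on disjoint data, with $v=1$ and failure probability $\beta/(p+1)$. From the viewpoint of one instance, all the others are part of the analyst. This gives both accuracy and privacy. Since $2^j=O(1/\alpha)$, scale $j$ uses
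$$\tilde O\Big(\frac{2^j\sqrt{dT/2^j}}{\varepsilon}+4^j\Big)\le\tilde O\Big(\frac{\sqrt d}{\varepsilon\alpha^{3/2}}+\frac1{\alpha^2}\Big)$$
samples. Sum over $j$ and solve for $\alpha$. ∎

## 6. What remains open

The logarithmic factors in (1) are not optimized. The argument uses the linearity of statistical queries and does not cover the general low-sensitivity queries of [3]. Corollary 9 is an improved upper bound only: I do not know whether the exponent $2/3$ is optimal.
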